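\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\nd}{\mathrm{nd}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Tc}{\mathcal{T}}

\begin{document}

\title[Knots with a surgery to a given $L$-space]{Only finitely many knots admit a surgery to a given $L$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{L-space surgery, Berge conjecture, simple knot Floer homology}

\begin{abstract}
We show that every $L$-space, and in particular every lens space, is obtained by Dehn surgery on only finitely many knots in $S^3$. More generally, a rational homology sphere contains, up to homeomorphism, only finitely many fibered knots of rational genus at most $1/2$.
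\end{abstract}

\maketitle

\section{Introduction}
Knots with simple knot Floer homology are at the center of the approach to the Berge conjecture proposed in \cite{BGH,Hed,Ras2}. These are the knots $K\subset Y$ for which $\widehat{\mathrm{HFK}}(Y,K)$ and $\widehat{\mathrm{HF}}(Y)$ have equal rank. Eftekhary \cite{Ef} proved that the core of a positive $n$-surgery on a knot $K\subset S^3$ has this property exactly when $n\geq 2g(K)$ and the resulting manifold is an $L$-space. A given $L$-space leaves finitely many possibilities for the Floer homology of $K$. The open part of the program is to pass from the Floer homology to the knot.

For a lens space, the Berge conjecture \cite{Berge} predicts a finite list of knots. Greene \cite{Greene} proved that the list gives the right lens spaces and the right Floer homology groups. It is known to give the right knots for non-hyperbolic knots, for slopes at least $4g(K)-1$ (Baker \cite{Baker}), for tunnel number one (Li, Moriah and Pinsky \cite{LMP}), and for genus at most five (Schmalian and Sivek \cite{SS}). To our knowledge, it was not known that the number of knots with a surgery to a given lens space is finite. For general three-manifolds this number can be infinite, whatever the integral slope \cite{Oso,AJLO}. We prove two theorems. The first one settles the finiteness question for all $L$-spaces.

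\begin{thm}\label{thm:Lspace}
Let $Y$ be an $L$-space. Only finitely many knots in $S^3$ have a non-trivial Dehn surgery homeomorphic to $Y$.
\end{thm}

The second theorem concerns the core of the surgery and does not mention Floer homology. A knot $K$ in a rational homology sphere $Y$ is \emph{fibered} if its exterior fibers over the circle. Let $\Sigma$ be the connected fiber and let $p$ be the order of $K$ in $\mathrm{H}_1(Y;\Z)$. We say that $K$ has \emph{small genus} if
\begin{equation}\label{eq:small}
-\chi(\Sigma)\leq p .
\end{equation}
Equivalently, its rational genus is at most $1/2$.

\begin{thm}\label{thm:main}
Up to homeomorphism of pairs, a rational homology sphere contains only finitely many fibered knots of small genus.
\end{thm}

For comparison, Calegari and Gordon \cite{CG} describe the knots of rational genus below $1/402$ in any three-manifold, and Baker's theorem concerns rational genus below $1/4$ in lens spaces. The bound $1/2$ cannot be replaced by an arbitrary constant, since Stallings twists \cite{St} give infinitely many fibered knots of genus two in $S^3$.

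\begin{cor}\label{cor:main}
\textup{(a)} For each $g$, only finitely many knots of genus $g$ in $S^3$ have a non-trivial lens space surgery.

\textup{(b)} Consider the cores of positive integral surgeries on knots with irreducible exterior in homology sphere $L$-spaces. Up to homeomorphism, a given three-manifold contains only finitely many such cores with simple knot Floer homology.
\end{cor}

Hedden and Watson \cite{HW} conjectured that only finitely many knots share the Floer homology of a given $L$-space knot; see \cite{BM} for results on twist families. Their conjecture would imply Theorem~\ref{thm:Lspace}, and part (a) proves it within the class of knots with lens space surgeries. We prove neither that conjecture in full nor the Berge conjecture, and our argument gives no explicit bound on the number of knots.

In Section~\ref{sec:disks} we show that \eqref{eq:small} allows certain disks and annuli in $Y$ to be replaced by ones which miss $K$. In Section~\ref{sec:families} we use this to present an infinite family of knots by regluing fixed subsurfaces of fibers, in such a way that no regluing can cancel another in $Y$. In Section~\ref{sec:reglue} we show that such regluings change $Y$.

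\section{Three-manifold background}
\subsection{Fibered knots and slopes}
Manifolds are compact and oriented unless stated otherwise. Let $K\subset Y$ be fibered, with exterior $M=Y-\nd(K)$ and fibration $\pi:M\to S^1$. The fiber $\Sigma$ generates $\mathrm{H}_2(M,\partial M)=\Z$. Thus a meridian of $K$ meets $\partial\Sigma$ in $p$ points, all of the same sign. Floer homology enters through the following theorem.

\begin{thm}[\cite{OS-lens,OS-rational,Gh,Ni}]\label{thm:floer}
If $p/q$-surgery on a non-trivial knot $K\subset S^3$ is an $L$-space, with $q\neq0$, then $K$ is fibered and $|p/q|\geq 2g(K)-1$.
\end{thm}

We write $\Delta$ for the distance between slopes on a torus, and $\tau_f$ for the Dehn twist along a curve $f$. We say that slopes $s_i$ \emph{tend to} a slope $h$ if $s_i=c_ih+o(c_i)$ in real homology, with $|c_i|\to\infty$. Suppose that $f\neq h$, and that $s_i$ tends to $h$ or is constantly equal to $h$. The formula $\tau_f^n(s)=s+n(s\cdot f)f$ shows that
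\begin{equation}\label{eq:tend}
\tau_f^{n_i}(s_i)\ \text{ tends to } f\ \text{ whenever } |n_i|\to\infty .
\end{equation}
Moreover, $\Delta(s_i,s_i')\to\infty$ for any sequence $s_i'$ which tends to $f$.

\subsection{Curves and annuli}\label{sub:annuli}
Let $W$ be a connected surface of genus $g$ with $b>0$ boundary curves, and put $\xi(W)=3g+b$. Its mapping class group $\Mod(W)$, relative to the boundary, is generated by Dehn twists. A simple closed curve is \emph{essential} if it is not null-homotopic, and \emph{non-peripheral} if in addition it is not parallel to $\partial W$.

For $\xi(W)\geq4$ let $d$ be the distance in the graph of arcs and curves of $W$. It is bounded above in terms of the intersection number. The graph is Gromov hyperbolic and quasi-isometric to the curve graph (the Farey graph if $\xi=4$), on which $\Mod(W)$ acts with finitely many orbits of edges \cite{MM}. The \emph{translation distance} of a homeomorphism $\theta$ is $\min_x d(x,\theta x)$.

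Let $X$ be irreducible and let $R\subset\partial X$ be incompressible. A map of an annulus to $(X,R)$ is \emph{essential} if it is $\pi_1$-injective and not homotopic into $R$. Every essential annulus can be homotoped into the characteristic submanifold of $(X,R)$, whose components are $I$-bundles and Seifert spaces \cite{JS,Jo}. For a component $W$ of $R$ with $\xi(W)\geq 4$ there are therefore two possibilities. Either $W$ is, up to a collar, a horizontal boundary component of one of these $I$-bundles, or $W$ contains a non-peripheral curve $m$ which misses the characteristic submanifold. We call such an $m$ a \emph{barrier}. Every end in $W$ of an essential annulus can be homotoped off $m$.

\subsection{Hyperbolic geometry}
The normalized length $L(s)$ of a slope on a cusp is its length divided by the square root of the area of the cusp torus. It satisfies
\begin{equation}\label{eq:area}
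L(s)L(s')\geq\Delta(s,s').
\end{equation}
On the boundary of a maximal cusp every slope has length at least $1$, so the area is at least $\sqrt3/2$. We use the following results.

\begin{enumerate}
\item[(H1)] Let $(V,P)$ be a pared manifold with $\partial V-P$ incompressible. The discrete faithful representations of $\pi_1V$ in $\mathrm{PSL}_2(\mathbb{C})$ which are parabolic on $P$ are bounded, up to conjugacy, on each component of the complement of the characteristic submanifold. This follows from the first assertion of \cite[Theorem 0.1]{Th}; see also \cite{MoSh}.
\item[(H2)] For all large $\ell$ there is a constant $k=k(W,\ell)$ such that, for any discrete faithful representation of $\pi_1W$ which is parabolic on $\partial W$, the curves of length at most $\ell$ form a $k$-quasiconvex subset of the curve graph \cite[\S3]{Min}; see also \cite{BBCM}.
\item[(H3)] If the translation distances of pseudo-Anosov maps of $W$ tend to infinity, then so does the area of every maximal cusp of their mapping tori. This follows from \cite[Theorem 1.2]{FS}, since in a Gromov hyperbolic graph the translation distance and the stable translation distance differ by a bounded amount.
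\item[(H4)] If a surface $F$ with $\chi(F)<0$ is mapped $\pi_1$-injectively to a finite volume hyperbolic manifold with $\partial F$ parabolic, then each curve of $\partial F$ has length at most $6|\chi(F)|$ on its maximal cusp \cite{Agol,La1}.
\item[(H5)] Suppose that some cusps in a sequence of finite volume hyperbolic manifolds are filled, that their number is bounded, and that the normalized lengths of all the filling slopes tend to infinity. Then the filled manifolds are eventually hyperbolic, and the cores are geodesics whose lengths tend to zero \cite{HK}.
\end{enumerate}

\section{Disks and annuli after a large surgery}\label{sec:disks}
Let $K\subset Y$ be a fibered knot. A \emph{block} is a submanifold $B=W\times I$ of $\pi^{-1}(I)\cong\Sigma\times I$, where $I\subset S^1$ is an interval and $W\subset\mathrm{int}\,\Sigma$ is a connected $\pi_1$-injective subsurface other than a disk. Its top and bottom $W^+$ and $W^-$ are its \emph{lids}. The block is \emph{annular} if $W$ is an annulus. For a finite collection of blocks, always taken over disjoint intervals, put
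$$X=Y-\bigcup_j\mathrm{int}\,B_j,\qquad N=X-\nd(K).$$

\begin{thm}\label{thm:push}
Suppose that $K$ has small genus.
\begin{enumerate}
\item[(a)] No essential curve in a lid bounds a disk in $X$.
\item[(b)] If two essential curves in the lids cobound an annulus in $X$, then there is an annulus in $N$ with the same oriented boundary.
\end{enumerate}
\end{thm}

The new annulus need not be isotopic to the old one. The first two steps of the proof are versions of familiar arguments with Scharlemann cycles; compare \cite{CGLS,HM,MaSa}. The third step, in which the fiber moves, is needed for the case of equality in \eqref{eq:small}.

\begin{proof}
We prove (a) and then (b) by the same argument. Among the disks, or annuli, with the given oriented boundary, choose $P$ to minimize $t=|P\cap K|$. Essential curves of a fiber are non-trivial in $\pi_1M$, so in both cases it suffices to show that $t=0$. Assume that $t>0$.

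The surface $P^\circ=P\cap N$ is incompressible in $N$, and hence $\pi_1$-injective. Indeed, a compression would either reduce $t$ or turn an annulus into disks excluded by (a). Make the $t$ meridians in $\partial P^\circ$ transverse to the fibers, and number them by $\Z/t\Z$ in the direction of $\partial\Sigma$. Make $\pi|_{P^\circ}$ a Morse function with distinct critical values. Since $P$ misses the vertical sides of the blocks, a vertical isotopy moves all critical values out of the intervals of the blocks.

Call a fiber $S$ \emph{regular} if it misses the blocks and is transverse to $P^\circ$. Then $S\cap P^\circ$ consists of circles and $pt/2$ arcs. As both surfaces are oriented, each arc joins two meridians at which $K$ crosses $P$ with opposite signs. Cut $S$ along the arcs, and call the components \emph{regions}. Each boundary curve of a region alternates between arcs and \emph{corners} in $\partial S$. A corner has \emph{type} $k$ if it runs from the meridian $k$ to the meridian $k+1$.

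\emph{Step 1. No disk region has all its corners of one type.}
Suppose that $F$ is such a region, of type $k$. Circles of $P\cap\mathrm{int}\,F$ bound disks in $P^\circ$, and we remove them by disk exchanges. Delete from $P$ the meridian disks $k$ and $k+1$, and add the annulus of $\partial M$ containing the corners of type $k$. The two disks have opposite signs, so the result is orientable. The curve $\partial F$ lies on it and always crosses the new annulus in the same direction, so it is non-separating. Compressing along $F$ gives a surface homeomorphic to $P$, with the same oriented boundary, which meets $K$ in $t-2$ points. This contradicts the choice of $P$.

\emph{Step 2. Every region which is not a disk is an annulus, and on each of its two boundary curves the corners have a single type.}
Suppose that along the boundary of a region a corner of type $k$ is followed by one of type $l$. The arc between them joins the meridians $k+1$ and $l$, so $l\neq k+1$. Define the \emph{drop} on this side of the arc to be the residue of $k-l$ in $\{0,\dots,t-2\}$. On the other side of the arc, type $l-1$ is followed by type $k+1$. Thus the two drops add up to $t-2$.

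The sum of the drops along a boundary curve is a multiple of $t$. Let $t\,w(F)$ be their sum over the whole boundary of a region $F$. Then
$$\sum_F w(F)=\frac{p(t-2)}{2},\qquad \sum_F\chi(F)=\chi(\Sigma)+\frac{pt}{2},$$
and \eqref{eq:small} gives
\begin{equation}
\sum_F\big(\chi(F)-w(F)\big)=\chi(\Sigma)+p\geq0 .
\end{equation}
By Step 1 no term on the left is positive. So every term vanishes, and a region which is not a disk has $\chi(F)=w(F)=0$.

\emph{Step 3. Moving the fiber.}
Let $U\subset P^\circ$ be the union of the components of level sets of $\pi$ which meet $\partial M$. Such a component is an arc, a cross, or an arc with a loop attached at a saddle. Each of these loops is parallel to a nearby level circle outside $U$. These circles form the frontier of a neighborhood of $U$. If they all bounded disks in $P^\circ$, the disks would miss $U$, and $P$ would have a closed component. So one of the circles, say $C$, is essential in $P^\circ$, and hence in the regular fiber $S$ which contains it.

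In a regular fiber $S'$ just on the other side of the saddle, $C$ has been joined by a band to an arc of $S\cap P^\circ$, and nothing else has changed. By Step 2 the region of $S$ containing $C$ is an annulus, and $C$ is its core. The band joins $C$ to a boundary curve $C'$ of this region, whose corners have a single type. The annulus between $C$ and $C'$, cut along the band, is a disk region of $S'$ with the same corners as $C'$. This contradicts Step 1.
\end{proof}

\section{Infinite families of fibered knots}\label{sec:families}
To \emph{reglue} a block $W\times I$ by $\psi\in\Mod(W)$ is to remove it and put it back, using $\psi$ on the upper lid and the identity elsewhere. The result is again a closed three-manifold containing a knot whose exterior fibers, with the same $\Sigma$, the same $p$ and the same blocks. The manifolds $X$ and $N$ do not change.

\begin{prop}\label{prop:model}
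Let $K_1,K_2,\dots$ be fibered knots of small genus in a rational homology sphere $Y$, such that no two pairs $(Y,K_i)$ are homeomorphic. After passing to a subsequence, there is a non-empty collection of blocks $B_j=W_j\times I_j$ for $K_1$ such that $(Y,K_i)$ is obtained by regluing them by classes $\psi_{ij}$, and the following conditions hold.
\begin{enumerate}
\item[(M1)] If $B_j$ is annular, then $\psi_{ij}$ is the $n_{ij}$-th power of the Dehn twist, and $|n_{ij}|\to\infty$ as $i\to\infty$.
\item[(M2)] If $B_j$ is not annular, then $\xi(W_j)\geq4$ and $d(x,\psi_{ij}x)\to\infty$ for every non-peripheral curve $x\subset W_j$.
\item[(M3)] No annulus in $X$ joins an essential curve in a lid of an annular block to an essential curve in a lid of another block.
\item[(M4)] Let $J\subset X$ be an $I$-bundle with horizontal boundary in the lids. Suppose that one component of its horizontal boundary is, up to a collar, a lid of a non-annular block $B_j$. Then $J$ is a product joining $W_j^+$ to $W_j^-$. After the $i$-th regluing $J$ and $B_j$ form a mapping torus, and the translation distance of its monodromy tends to infinity with $i$.
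\end{enumerate}
\end{prop}

In the situation of (M4) we call $B_j$ a \emph{returning} block. The passage to smaller subsurfaces in the proof is in the spirit of the hierarchies of Masur and Minsky \cite{MM}.

\begin{proof}
We have $p\leq|\mathrm{H}_1(Y;\Z)|$, so by \eqref{eq:small} we may assume that $p$ and $\Sigma$ do not depend on $i$. Choose the monodromies so that their suspension flows have the meridians as orbits on the boundary. On $\partial\Sigma$ they are then free periodic maps of order $p$, and we may assume that they all agree there. So every $(Y,K_i)$ is obtained from $(Y,K_1)$ by regluing one block, whose surface is $\Sigma$ minus a collar. (If $\Sigma$ is a disk no block is needed.)

Consider all presentations of infinite subsequences by regluing a fixed collection of blocks for a fixed knot. After performing the first regluing, we may always take the fixed knot to be the first member of the subsequence. Order the presentations lexicographically by the numbers of blocks with each value of $\xi$, starting from the largest value. Choose a minimal one. It has at least one block, since the knots are distinct. Even after passing to a further subsequence, it is impossible to drop a block or to replace it by several blocks with smaller $\xi$.

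If $\psi_{ij}$ were constant along a subsequence, we could include it in the monodromy of the fixed knot and drop $B_j$. This gives (M1).

A pair of pants can be replaced by three annuli, so $\xi(W_j)\neq 3$. Suppose that $d(x,\psi_{ij}x)$ is bounded along a subsequence, and write $\psi_i=\psi_{ij}$. We may assume that there are paths $x=x^i_0,\dots,x^i_r=\psi_ix$ in the curve graph, of a fixed length $r\geq1$, and classes $g^i_k\in\Mod(W_j)$ taking $(x^1_k,x^1_{k+1})$ to $(x^i_k,x^i_{k+1})$. Then
$$\psi_i=g^i_0\cdot\big((g^i_0)^{-1}g^i_1\big)\cdots\big((g^i_{r-2})^{-1}g^i_{r-1}\big)\cdot\big((g^i_{r-1})^{-1}\psi_i\psi_1^{-1}\big)\cdot\psi_1 ,$$
and the factors before $\psi_1$ fix the curves $x^1_0,\dots,x^1_r$ respectively. The classes supported in the complement of a curve have finite index in its stabilizer. So, along a subsequence, $\psi_i$ is a product of a fixed form, whose factors are constant or are supported in fixed subsurfaces with smaller $\xi$. Placing the factors at different heights in $I_j$ replaces $B_j$ by smaller blocks. This contradiction gives (M2).

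For the remaining conditions, note that a twist along an annulus in $N$ with boundary in the lids is a homeomorphism of $(X,K_1)$. It restricts to a pair of opposite Dehn twists on $\partial X$. We may change the gluing maps by this pair of twists without changing the resulting knot. By Theorem~\ref{thm:push}(b), \emph{the same change is allowed for any annulus in $X$ joining essential curves of the lids}.

An annulus as in (M3) would let us move all the twisting of the annular block to the other block, and then drop the annular block. This gives (M3).

Now let $J$ be as in (M4), and suppose first that it is a twisted $I$-bundle. Then $\partial J$ consists of a copy of $W_j$ and annuli. Replace these by annuli in $N$ with the same oriented boundaries. This gives a $2$-cycle in the exterior $M$ of $K_1$. We evaluate on it the Euler class of the plane field tangent to the fibers, using the section tangent to $\partial W_j$. The lid contributes $\pm\chi(W_j)\neq0$. Each annulus lifts to the cover $\Sigma\times\R$, where the plane field is pulled back from the trivial bundle $T\Sigma$. It thus contributes the difference between the winding numbers of two homotopic essential simple curves in $\Sigma$. This is zero, because such curves are isotopic. So the Euler class is non-zero on the cycle, although $\mathrm{H}_2(M;\Q)=0$.

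Hence $J$ is a product. If its other end lies in a lid of another block, the vertical annuli of $J$ let us move every Dehn twist of $W_j$ to that block, and drop $B_j$. So the other end lies in the other lid of $B_j$. Being $\pi_1$-injective and homeomorphic to $W_j$, it is that lid minus a collar. The vertical annuli now let us conjugate the monodromy of the mapping torus by any element of $\Mod(W_j)$. If the translation distances were bounded along a subsequence, we could arrange in this way that a fixed curve is moved a bounded distance. The new presentation would be minimal and would violate (M2).
\end{proof}

\section{Regluing the blocks}\label{sec:reglue}
From now on the knot plays no role. The next theorem is related to Lackenby's theorem on attaching handlebodies to a simple manifold \cite{La2}, but here $X$ may contain essential annuli and tori.

\begin{thm}\label{thm:reglue}
Let $Y_i$ be rational homology spheres obtained by regluing a non-empty collection of blocks with exterior $X$. Suppose that no essential curve in a lid bounds a disk in $X$, and that \textup{(M1)--(M4)} hold. Then the $Y_i$ are not all homeomorphic.
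\end{thm}

Assume that they are. The hypotheses pass to a prime summand of $X$ with non-empty boundary. Attaching its blocks gives a connected summand of $Y_i$, and there are finitely many of these. So we may assume that $X$ is irreducible. We pass to subsequences freely.

Let $E_i$ be obtained from $Y_i$ by removing the annular blocks, and the solid tori $(\text{collar of }\partial W_j)\times I_j$ of the other blocks. The non-annular blocks give disjoint properly embedded incompressible surfaces $W_j\subset E_i$. Let $\mathcal{W}$ be their union. Cutting $E_i$ along $\mathcal{W}$ gives $X$, so $E_i$ is irreducible. Let $R\subset\partial X$ consist of the two copies of $\mathcal W$.

Each torus of $\partial E_i$ has a \emph{level slope} $\lambda$, the slope of its curves in the lids. The manifold $Y_i$ is a Dehn filling of $E_i$. The filling slope is a fixed slope $\mu$ on a torus meeting $\mathcal{W}$, and it is $\mu\pm n_{ij}\lambda$ on the boundary of an annular block. In both cases $\Delta(\mu,\lambda)=1$.

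If $E_i$ is a solid torus or $T^2\times I$, then all blocks are annular. In the first case the level slope does not bound a disk. In the second case the two level slopes differ, by (M3). In both cases $|\mathrm{H}_1(Y_i;\Z)|\to\infty$, a contradiction. So $E_i$ has incompressible boundary and a JSJ decomposition into hyperbolic and Seifert \emph{pieces}, none of which is $T^2\times I$. Fibers of adjacent Seifert pieces never match. All tori in $Y_i$ separate.

\begin{lem}\label{lem:JSJ}
We may assume the following. Each $W_j\subset\mathcal{W}$ has a \emph{core}, the complement of collars of some of its boundary curves, which is properly embedded in a hyperbolic piece. Each of these collars is a vertical annulus in a single Seifert piece. The $E_i$ differ only by regluing along the cores, and they have the same system $\Tc$ of JSJ tori.
\end{lem}

\begin{proof}
Let $T\subset E_i$ be an incompressible torus meeting $\mathcal{W}$ minimally. A curve of $T\cap W_j$ is an end of essential annuli of $(X,R)$ on both sides. Suppose that it is non-peripheral. If $B_j$ is not returning, both of its lids contain barriers, and the curve can be homotoped off each of them. This contradicts (M2) for large $i$. If $B_j$ is returning, the product $J$ is a component of the characteristic submanifold and the annuli are vertical in it. The monodromy then has a periodic curve, which contradicts (M4) for large $i$. Thus $T$ meets $\mathcal{W}$ only in peripheral curves.

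Apply this to the JSJ tori $\Tc$ of one $E_{i_0}$, with $i_0$ large. They cut $W_j$ into a core and annuli which are essential in the pieces. Such an annulus is vertical for a Seifert fibration of its piece, so two of them cannot be adjacent. If a core lay in a Seifert piece it would be horizontal, and the block would be returning with periodic monodromy. So the cores lie in hyperbolic pieces.

We obtain $E_i$ from $E_{i_0}$ by regluing along the cores. This changes a piece $G$ containing cores into an irreducible manifold $G_i$ with incompressible boundary. For large $i$ the arguments above show that $G_i$ is not Seifert fibered, and that an incompressible torus in $G_i$ can be isotoped off the support of the regluing. The torus is then boundary parallel in $G$. The region of parallelism has abelian fundamental group, so it misses the support, and the torus is boundary parallel in $G_i$. By Thurston's hyperbolization theorem $G_i$ is hyperbolic.
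\end{proof}

In part (a) of the next lemma we bound a cusp area from below by counting short arcs, an idea taken from \cite{FS}.

\begin{lem}\label{lem:long}
Let $T$ be a boundary torus of a hyperbolic piece $G_i$.
\begin{enumerate}
\item[(a)] If $T$ meets a core in the slope $\lambda$, then the area of its maximal cusp tends to infinity, and $L(s_i)\to\infty$ for any slopes $s_i\neq\lambda$.
\item[(b)] Suppose that $T$ misses the cores, and that no annulus in $X$ joins the slope $h$ on $T$ to $R$. If $s_i$ tends to $h$, then $L(s_i)\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Cutting $G_i$ along its cores gives a pared manifold $V$, possibly disconnected, which does not depend on $i$. The hyperbolic structures of the $G_i$ give representations of its components as in (H1).

(a) By (H4), $\lambda$ has bounded length. If the area tends to infinity then $L(\lambda)\to0$, and \eqref{eq:area} gives the second assertion. If the core $W$ belongs to a returning block, then $G_i$ is the corresponding mapping torus and (H3) applies.

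Otherwise the two copies of $W$ in $\partial V$ contain barriers $m^+$ and $m^-$ for $V$. By (H1) their lengths in $G_i$ are at most some $\ell$, which we take large enough for (H2). By (M2) their distance, as curves of $W\subset G_i$, tends to infinity. Fix $n$, and a constant $D$ which is large in terms of $\ell$ and $W$. By (H2), for large $i$ there are curves $\gamma_1,\dots,\gamma_n\subset W$ of length at most $\ell$, at distance at least $D$ from each other and from $m^\pm$.

We use the following observation.
\begin{enumerate}
\item[$(*)$] If $u\in\pi_1G_i-\pi_1W$, then for one choice of sign every element of $\pi_1W\cap u(\pi_1W)u^{-1}$ can be homotoped off $m^\pm$.
\end{enumerate}
Indeed, this group fixes two edges of the tree dual to the cores. So it fixes the edge of $W$ and an adjacent edge. Its non-trivial elements are therefore ends of essential annuli in $V$, all on the same side of $W$.

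A parabolic element has centralizer $\Z^2$, so $(*)$ shows that $\gamma_k$ is not parabolic. Realize it by a pleated surface homotopic to $W$. In the induced hyperbolic metric, consider the horocycle of length $1/2$ about a fixed puncture on $T$, and expand it until it touches itself. This gives a simple essential arc $a_k$ from the horocycle to itself, of length at most $2\log(4\pi|\chi(W)|)$. By the collar lemma, $a_k$ meets $\gamma_k$ a bounded number of times. Since $D$ is large, the arcs $a_k$ are distinct and each crosses both $m^+$ and $m^-$ essentially.

Let $b\in\pi_1W$ be the loop about the puncture, and let $H\subset\mathbb{H}^3$ be the horoball over the maximal cusp which is fixed by $b$. A point which $b$ moves by at most $1/2$ lies in $H$. So $a_k$ lifts to a path of bounded length from $H$ to a horoball $g_kH\neq H$, where $g_k\in\pi_1W$.

Suppose that $ug_kH=g_lH$, with $k\neq l$ and $uH=H$. If $u\in\pi_1W$, then $u$ and $g_l^{-1}ug_k$ are powers of $b$, so $a_k=a_l$, which is false. Otherwise we use that the stabilizer of $H$ is abelian, so that $u$ conjugates $b\,g_kbg_k^{-1}$ to $b\,g_lbg_l^{-1}$. The latter element crosses both $m^+$ and $m^-$ essentially, because $a_l$ does. This contradicts $(*)$.

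Thus there are $n$ horoballs at bounded distance from $H$ which are inequivalent under its stabilizer. Take $H=\{z\geq1\}$ in the upper half space. These horoballs and their translates have disjoint interiors and Euclidean diameters bounded below, so their points of tangency are uniformly separated. The cusp area is therefore at least a fixed multiple of $n$, and $n$ was arbitrary.

(b) If $G_i$ contains no core, it does not depend on $i$ and the assertion is clear. Otherwise, suppose first that an annulus in $V$ joins a slope $h'$ on $T$ to a curve $\gamma$ in a core $W$. Then $h'\neq h$, and $\gamma$ is non-peripheral. Applying (H4) to $W$ cut along $\gamma$ shows that $L(h')$ is bounded. Since $\Delta(s_i,h')\to\infty$, the assertion follows from \eqref{eq:area}.

If there is no such annulus, $T$ is parallel into a component of the complement of the characteristic submanifold of $V$. Its fundamental group is non-abelian, as otherwise it would be a thickened torus and would supply such an annulus. By (H1) the representations of this group subconverge up to conjugacy, and the limits are discrete and faithful \cite{Jor}. So the marked Euclidean shapes of $T$ lie in a compact set, and $L(s_i)\to\infty$.
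\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reglue}]
Each torus of $\Tc\cup\partial E_i$ divides $Y_i$ into two \emph{sides}. The sides \emph{of a piece} are the closures of the components of its complement in $Y_i$.

\medskip\noindent\textbf{Claim.} \emph{After passing to a subsequence, each side $U_i$ satisfies one of the following.
\begin{enumerate}
\item[(1)] It is irreducible with incompressible boundary.
\item[(2)] It is a solid torus containing no hyperbolic piece, and $\partial U_i$ meets $\mathcal{W}$ in a slope other than its meridian.
\item[(3)] It is a solid torus containing no hyperbolic piece and missing $\mathcal{W}$. Its meridians tend to a slope $h$ which is isotopic in $U_i\cap X$ to the level slope of an annular block. Either $U_i$ is that block, or $h$ is the fiber of the piece in $U_i$ adjacent to $\partial U_i$.
\end{enumerate}}

We use induction on the number of pieces in $U_i$. The filling solid tori satisfy (2) or (3). In general, let $P$ be the piece in $U_i$ adjacent to $\partial U_i$, and let $P_i$ be its union with those of its sides in $U_i$ which are solid tori. If $P_i$ is irreducible with incompressible boundary, then (1) holds.

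Suppose that $P$ is hyperbolic. Lemma~\ref{lem:long}(a) applies to the filled cusps which meet $\mathcal{W}$. The other filled cusps bound sides of type (3), and Lemma~\ref{lem:long}(b) applies to them because of (M3). By (H5), $P_i$ is hyperbolic.

Suppose that $P$ is Seifert fibered with fiber $f$. For large $i$ none of the meridians equals $f$, so the fibration extends over $P_i$. We need only consider the case where $P_i$ is a solid torus. Then $P_i=U_i$, and its meridian is not $f$. If $P$ meets $\mathcal{W}$, it contains a vertical annulus of $\mathcal W$ leading to a hyperbolic piece. That piece must lie across $\partial U_i$, so (2) holds.

If $P$ misses $\mathcal{W}$, all the filled sides have type (3). A side with $h\neq f$ gives a singular fiber whose order tends to infinity. A side with $h=f$ is an annular block and gives a regular fiber; by (M3) there is at most one of these. Now $P_i$ has at most one singular fiber, and $P$ is neither a solid torus nor $T^2\times I$. So there is a block with $h=f$, together with exactly one singular fiber of $P$ or exactly one other filled side. Twisting along a vertical annulus changes the filling slope $\mu\pm n_{ij}f$ of the block to $\mu$, and acts on $\partial U_i$ by $\tau_f^{\pm n_{ij}}$. Hence the meridian of $U_i$ is $\tau_f^{\pm n_{ij}}(s_i)$, where $s_i$ either equals or tends to a fixed slope other than $f$. By \eqref{eq:tend} the meridians tend to $f$. Thus (3) holds, and the claim is proved.

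\medskip
From now on $P_i$ denotes the union of a piece $P$ with all of its solid torus sides. If $P$ is hyperbolic, the argument above shows that $P_i$ is a hyperbolic JSJ piece of $Y_i$, possibly all of $Y_i$. If $P$ has a solid torus side, $P_i$ contains a closed geodesic whose length tends to zero. If it has none but contains a core, its volume tends to infinity by Lemma~\ref{lem:long}(a). Both are impossible, as the $Y_i$ are homeomorphic. So $\mathcal{W}$ is empty and only Seifert pieces have solid torus sides. Two cases remain. In both we use the classification of Seifert fibrations \cite{Or}.

\emph{Case 1. Some piece $P$, with fiber $f$, has a solid torus side $U_i$ with $h\neq f$.}
Choose such a side which is maximal under inclusion. Then $P_i$ is not a solid torus, since otherwise it would be a larger such side of the next piece. It has a singular fiber whose order tends to infinity. If $P_i$ has boundary, this boundary is incompressible in $Y_i$, and the fiber is a singular fiber of a JSJ piece of $Y_i$. Its order is then bounded, a contradiction. So $P_i=Y_i$.

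A fixed closed manifold has fibrations with singular fibers of arbitrarily large order only if these fibrations have base $S^2$ and at most two singular fibers. So the other side of $\partial U_i$ is a solid torus as well. By the claim its meridians tend to $f$, while those of $U_i$ tend to $h$. Hence $|\mathrm{H}_1(Y_i;\Z)|\to\infty$, a contradiction.

\emph{Case 2. Every solid torus side of a piece is an annular block whose level slope is the fiber.}
Each piece has at most one such side, and no $P_i$ is a solid torus. If some $P_i$ is closed, its base orbifold is fixed and its Euler number is unbounded, which is impossible. So all the $P_i$ have incompressible boundary. For a piece with a block, changing $i$ amounts to twisting one boundary torus of $P_i$ along the fiber, by a power which tends to infinity.

Some of the $P_i$ may be products $T^2\times I$. The others are the JSJ pieces of $Y_i$ for large $i$. Indeed, if such a $P_i$ is Seifert fibered, its fiber slope is that of $P$, with one exception. When a piece with a block becomes the twisted $I$-bundle over the Klein bottle, there is a second fiber slope, and it tends to the first. Repeated use of \eqref{eq:tend} now shows that fibers do not match across a torus of $\Tc$ or across a chain of products.

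Call a slope on the boundary of a JSJ piece \emph{preferred} if it is a fiber of a Seifert fibration of the piece or, when the piece is hyperbolic, if it is no longer than the second shortest slope on its cusp. Each piece has finitely many preferred slopes.

Suppose that there is a chain of products between two JSJ pieces. Take fixed preferred slopes $s$ and $s'$ of these pieces, different from the fibers of the adjacent products. By \eqref{eq:tend}, the image of $s$ at the other end of the chain tends to the fiber of the last product. Its distance from $s'$ therefore tends to infinity. This is impossible in a fixed manifold.

If there are no products, take a piece $P$ with a block. On each boundary torus of $P_i$ choose a fixed preferred slope of the adjacent piece, different from the fiber of $P$. Filling $P_i$ along these slopes gives a closed Seifert manifold with Euler number $e\pm n_{ij}$, for a constant $e$. Only finitely many numbers arise from a fixed manifold in this way. This last contradiction proves the theorem.
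\end{proof}

The results stated in the introduction now follow.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $Y$ contains infinitely many distinct fibered knots of small genus, and take the blocks of Proposition~\ref{prop:model}. By Theorem~\ref{thm:push}(a) they satisfy all the hypotheses of Theorem~\ref{thm:reglue}. But every regluing gives $Y$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lspace}]
Suppose that $p/q$-surgery on a non-trivial knot $K$ gives $Y$. By Theorem~\ref{thm:floer}, the core of the surgery is a fibered knot of order $|p|\geq 2g(K)-1=-\chi(\Sigma)$. By Theorem~\ref{thm:main} there are finitely many possibilities for its exterior, which is the exterior of $K$. The exterior determines $K$ up to mirror image \cite{GL}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) There are finitely many torus knots of genus $g$. For any other knot, a lens space slope is an integer \cite{CGLS} of absolute value at most $4g+3$ \cite{Ras1}. So finitely many lens spaces occur, and Theorem~\ref{thm:Lspace} applies to each.

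(b) If the core of $n$-surgery on $K$ has simple knot Floer homology, then $n\geq2g(K)$ and the top knot Floer group of $K$ has rank one \cite{Ef}. Hence $K$ is fibered \cite{Ni}, the core has small genus, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
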